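\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theor}{Theorem}[section]
\newtheorem{lem}[theor]{Lemma}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Dc}{\mathcal D}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\LB}{\operatorname{LB}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\la}{\lessapprox}
\newcommand{\one}{\mathbf 1}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

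\title[The Lenard--Balescu correction for weakly damped particles]{The Lenard--Balescu correction to mean field\\ for weakly damped Langevin particles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study $N$ Langevin particles on the torus, with an analytic mean-field interaction and a friction $\nu=N^{-a}$, starting from a stable homogeneous state that may be far from equilibrium. We prove that the mean-field approximation remains valid up to arbitrary polynomial times, and that its first correction, of size $(N\nu)^{-1}$, is generated by the nonlinear Lenard--Balescu operator. In dimension two this holds for every $a<1$, hence for relaxation times arbitrarily close in exponent to the collisional time $N$. In higher dimensions it holds for $a<6/7$. The noise acts only on velocities and no hierarchy is truncated. The proof expands the empirical measure into trees driven by its own martingale part. The trees are bounded pathwise in terms of the empirical measure itself, which leads to a closed bootstrap argument.
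\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Let $d\ge2$ and let $\T^d=(\R/2\pi\Z)^d$ carry its normalized Lebesgue measure. This work concerns the Langevin system
\begin{equation}\label{eq:L}
dX^i_t=V^i_t\,dt,\qquad
dV^i_t=-\frac1N\sum_{j=1}^N\nabla W(X^i_t-X^j_t)\,dt-\nu V^i_t\,dt+\sqrt{2\nu}\,\Theta^{1/2}dB^i_t,
\end{equation}
for $Z^i=(X^i,V^i)\in\T^d\times\R^d$, $1\le i\le N$. The potential $W$ is even and real-analytic, the $B^i$ are independent Brownian motions, and $\Theta$ is a positive definite matrix. A thermal bath corresponds to a scalar $\Theta$. The initial states are i.i.d.\ with law $f_\circ(v)\,dx\,dv$, where $f_\circ$ is a Schwartz probability density. We write $\mu_t=\frac1N\sum_i\delta_{Z^i_t}$ for the empirical measure, $F^{m,N}_t$ for the $m$-particle marginals, and $G^{2,N}=F^{2,N}-(F^{1,N})^{\otimes2}$ for the pair correlation.

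For such data the mean force vanishes. The mean-field prediction at time $t$ is therefore $f_{\nu t}$, where
\begin{equation}\label{eq:MF}
\partial_\theta f_\theta=\Ac f_\theta:=\Div_v\big((\Theta\nabla_v+v)f_\theta\big),\qquad f_0=f_\circ .
\end{equation}
According to Lenard and Balescu~\cite{Lenard,Balescu}, the interaction should nevertheless be felt on long times through the correlations that it creates. Set $\hat W(k)=\int_{\T^d}e^{-ik\cdot x}W$ and $\hat f(\eta)=\int e^{-i\eta\cdot v}f$, and define the dielectric function and the collision operator by
\begin{gather}
\Dc_f(k,\omega):=1+\hat W(k)|k|^2\int_0^\infty e^{i\omega u}\,u\hat f(ku)\,du,\qquad \operatorname{Im}\omega\ge0,\nonumber\\
\LB(f):=\pi\Div_v\sum_{k\ne0}\hat W(k)^2\,k\otimes k\int_{\R^d}\frac{\delta(k\cdot(v-v_*))}{|\Dc_f(k,k\cdot v)|^2}\big(f(v_*)\nabla f(v)-f(v)\nabla f(v_*)\big)dv_*.\label{eq:LB}
\end{gather}
The expected kinetic equation is
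\begin{equation}\label{eq:LBFP}
\partial_tf=\nu\Ac f+\tfrac1N\LB(f).
\end{equation}
For $\nu\gg N^{-1}$ its solution formally expands as $f_{\nu t}+(N\nu)^{-1}f^{(1)}_{\nu t}+\ldots$, with
\begin{equation}\label{eq:f1}
\partial_\theta f^{(1)}_\theta=\Ac f^{(1)}_\theta+\LB(f_\theta),\qquad f^{(1)}_0=0.
\end{equation}
To justify this term one has to follow correlations over times of order $\nu^{-1}$, in an almost Hamiltonian dynamics.

For \emph{fixed} friction, long-time estimates are by now well developed; see for instance~\cite{DT,LLF}. Our starting point is the work of Bernou and Duerinckx~\cite{BD}. For small interactions, they bounded all correlation functions uniformly in time with the optimal power of $N$, and deduced the Bogolyubov correction to mean field. Their proof rests on ergodic estimates for the linearized equation, and both the constants and the admissible strength of the interaction depend on the friction. The operator~\eqref{eq:LB} emerges from the Bogolyubov correction only as $\nu\downarrow0$, which is outside that setting. Later work on correlations and fluctuations includes~\cite{KJ,DJ}, on bounded time intervals, and uniform-in-time propagation of chaos has been obtained for Coulomb forces in~\cite{VPFP}.

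\emph{Without} friction, the Lenard--Balescu correction was obtained by Duerinckx~\cite{D21} for times at most logarithmic in $N$. Duerinckx and Saint-Raymond~\cite{DSR} reached a small power of $N$ for a tagged particle at equilibrium. Collisional time scales have been reached for simplified dynamics, namely for truncated hierarchies~\cite{Winter,DLB} and for a tagged particle in a gas without mutual interactions~\cite{BLB}. We refer to~\cite{DW} for the well-posedness of the kinetic equation itself.

Here we treat the full system~\eqref{eq:L}, out of equilibrium, with a friction that is a negative power of~$N$. In dimension two we cover every power above the collisional scale $\nu=N^{-1}$.

\subsection{Main results}
No smallness of the interaction is required. We only assume the Penrose condition along the mean-field evolution,
\begin{equation}\label{eq:Pen}
\inf\big\{|\Dc_{f_\theta}(k,\omega)|:\ \theta\ge0,\ k\in\Z^d\setminus\{0\},\ \operatorname{Im}\omega\ge0\big\}>0.
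\end{equation}
It holds in particular, for any given $f_\circ$ and $\Theta$, if $\sup_k|\hat W(k)|$ is small enough.

\begin{theor}[Lenard--Balescu correction]\label{th:main}
Assume~\eqref{eq:Pen} and let $\nu=N^{-a}$, where
\[0<a<1\quad\text{if $d=2$},\qquad 0<a<\tfrac67\quad\text{if $d\ge3$}.\]
There is $c>0$, depending only on $a,d$, with the following property. For all $A,\delta>0$, all Schwartz functions $\phi=\phi(v)$, and all sufficiently large $N$:
\begin{enumerate}[(i)]
\item the one-particle density satisfies
\[\sup_{0\le t\le N^A}\Big|\int\phi\,\Big(F^{1,N}_t-f_{\nu t}-\frac{1}{N\nu}f^{(1)}_{\nu t}\Big)\Big|\le\frac{N^{-c}}{N\nu};\]
\item with probability at least $1-N^{-A}$,
\[\sup_{0\le t\le N^A}\Big|\int\phi\,\Big(\mu_t-f_{\nu t}-\frac{1}{N\nu}f^{(1)}_{\nu t}\Big)\Big|\le\frac{N^{-c}}{N\nu}+N^{\delta-\frac12};\]
\item if $d=2$, then with the same probability $\sup_{t\le N^A}\|\nabla W*\mu_t\|_{L^\infty}\le N^{\delta-\frac12}$.
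\end{enumerate}
\end{theor}

For $a>\frac12$ the correction exceeds the central limit fluctuations, so~(ii) detects the Lenard--Balescu operator in a single realization of the system. The theorem also identifies, to leading order, the collision term in the first BBGKY equation.

\begin{cor}[Collision term]\label{cor}
In the same setting, uniformly in $0\le t\le N^A$,
\[-N\nu\int_t^{t+1/\nu}\!\!\int\nabla W(x-x_*)\cdot\nabla\phi(v)\,G^{2,N}_s(dz,dz_*)\,ds=\int_{\nu t}^{\nu t+1}\!\!\int\phi\LB(f_\theta)\,d\theta+O(N^{-c}).\]
\end{cor}

\begin{rem}[Sharpness]
If $\LB(f_\circ)\ne0$, then $f^{(1)}\not\equiv0$, so the mean-field error is exactly of order $(N\nu)^{-1}$. The correction may persist for all times. Indeed, let $f_\circ$ be the centered Gaussian with covariance $\Theta$, so that $f_\theta=f_\circ$. Testing~\eqref{eq:LB} with $\log f_\circ$ shows that $\LB(f_\circ)\ne0$ unless every $k\ne0$ with $\hat W(k)\ne0$ is an eigenvector of $\Theta$.
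\end{rem}

\subsection{Limitations}
We do not derive~\eqref{eq:LBFP} in the critical regime $a=1$, where its two terms are comparable. The exponent $\frac67$ comes from the method and we do not expect it to be optimal. The data are spatially homogeneous. The horizon $N^A$ is much longer than the relaxation time $\nu^{-1}$, but it is finite.

\subsection{Strategy and plan of the paper}
Transport and velocity diffusion together erase spatial structure in a time $T\approx\nu^{-1/3}$. This enhanced dissipation is familiar from the stability theory of weakly collisional plasmas~\cite{Bed,CLN}. During that time, a force of size $N^{-1/2}$ could displace a particle by $N^{-1/2}T^2$. Estimates in absolute value thus stop at $a=\frac34$. A \emph{random} force only produces a displacement $N^{-1/2}T^{3/2}\approx(N\nu)^{-1/2}$, in line with Dupree's theory~\cite{Dupree}. The task is to show that the self-consistent force is random enough.

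We expand the fluctuation field into trees, stop at a large finite order, and control the remainder through a high power of the linearized operator. This outline is borrowed from derivations of the wave kinetic equation~\cite{CG,DH1,DH2}. There the input is a family of independent variables. Here it is a martingale whose bracket is the unknown empirical measure. Three ingredients deal with this.
\begin{enumerate}[---]
\item Multiple stochastic integrals are bounded, with overwhelming probability, by the $L^2$ norm of their kernel with respect to the \emph{actual} empirical measure (Lemma~\ref{lem:mart}).
\item Such a norm is an integral over a graph. A weak decay of $\hat\mu_t$ in the velocity frequency suffices to gain a factor $T^{-1}$ on each edge of a spanning tree (Proposition~\ref{prop:tree}).
\item Each bracket in It\^o's product formula may cost a factor $T^{1/2}$, which leads to $a<\frac67$. In dimension two we remove this loss by subtracting a self-consistent deterministic profile (Lemma~\ref{lem:H}).
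\end{enumerate}
Section~\ref{sec:prel} contains the linear and probabilistic tools. The trees are estimated in Section~\ref{sec:tree}, the bootstrap is closed in Section~\ref{sec:boot}, and the collision operator is identified in Section~\ref{sec:LB}.

\subsection{Notation}
Throughout, $N$ is large, $A\ge1$, and times lie in $[0,N^A+1]$. Let $\jp\eta=(1+|\eta|^2)^{1/2}$ and
\[\e:=N^{-\frac12},\quad T:=\nu^{-\frac13}\log N,\quad \vt:=\e T^{\frac32},\quad L:=(\log N)^2,\quad\Lambda:=LT,\quad\Gamma(\eta):=\jp\eta^{-1}+T^{-1}.\]
Thus $\vt^2=(\log N)^3/(N\nu)$. We also set
\[\rho:=\begin{cases}T^{-1/2}&\text{if }d=2,\\ 1&\text{if }d\ge3,\end{cases}\qquad m:=(\rho^2T)^{1/4}.\]
The assumption on $a$ says precisely that $\vt m\le N^{-c}$ for some $c>0$.
\begin{enumerate}[---]
\item The symbol $\lesssim$ hides a constant independent of $N$, and $\la$ hides in addition a power of $\log N$. Both may depend on the order of the expansions. \emph{Negligible} means $O(N^{-D})$ for every $D$, and an event is \emph{overwhelming} if its complement has negligible probability.
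\item We write $X\prec Y$ if the event $|X|\le N^\delta Y+N^{-D}$ is overwhelming for all $\delta,D>0$, uniformly in the parameters. This is a variant of the stochastic domination of~\cite{EKY}.
\item All random variables below have $L^p$ norms at most $C_pN^C$. By Fubini's theorem, $\prec$ is then preserved by integration against deterministic measures of polynomial mass. By a union bound on a net, it holds simultaneously over a parameter set of polynomial size when both sides are H\"older continuous with polynomial constants.
\end{enumerate}

\section{Preliminary}\label{sec:prel}

\subsection{The fluctuation equation}
Let $e_{k,\eta}(z)=e^{-ik\cdot x-i\eta\cdot v}$ and $\hat\mu_t(k,\eta)=\int e_{k,\eta}\,d\mu_t$. We consider
\[g:=\e^{-1}(\hat\mu-\mathbf f),\qquad\mathbf f_t(k,\eta):=\one_{k=0}\hat f_{\nu t}(\eta).\]
The semigroup of the non-interacting dynamics is $(S_uh)(k,\eta)=D_u(k,\eta)h(k,\eta_u)$, where
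\[\eta_u:=e^{-\nu u}\eta+k\tau(u),\qquad\tau(u):=\frac{1-e^{-\nu u}}\nu,\qquad D_u(k,\eta):=\exp\Big(-\nu\int_0^u\eta_r\cdot\Theta\eta_r\,dr\Big).\]
In particular $f_\theta$ and $\partial_\theta f_\theta$ are bounded in the Schwartz class, uniformly in $\theta\ge0$. Define
\[(Ih)_t:=\int_0^tS_{t-s}h_s\,ds,\qquad B(h,h')(k,\eta):=-\sum_{l\ne0}(l\cdot\eta)\hat W(l)\,h(l,0)\,h'(k-l,\eta).\]
It\^o's formula gives
\begin{equation}\label{eq:g0}
g=\gamma+IB(g,\mathbf f)+\e IB(g,g),\qquad\gamma_t:=S_tg_0+\int_0^tS_{t-s}\,dM_s,
\end{equation}
with $dM_s(k,\eta)=-i\e\sqrt{2\nu}\sum_je_{k,\eta}(Z^j_s)\,\Theta^{1/2}\eta\cdot dB^j_s$.

\subsection{Linear estimates}

\begin{lem}\label{lem:damp}
If $k\ne0$, then $D_u\le\exp(-c\nu u\min(u,\nu^{-1})^2)$. If $k=0$, then $D_u\le\exp(-c|\eta|^2\min(1,\nu u))$. In both cases $|\partial_\eta^\alpha D_u|\lesssim_\alpha D_u^{1/2}$.
\end{lem}

\begin{proof}
For $k\ne0$, the function $y(r)=\eta_r\cdot k/|k|$ solves $y'=|k|-\nu y$. It is monotone, with $y'\ge\frac12$ as long as $y\le\frac1{2\nu}$. It therefore spends a time at most $u/2$ in $\{|y|\le\frac18\min(u,\nu^{-1})\}$, which gives the first bound. The second is explicit. Finally, $-\log D_u$ is a nonnegative quadratic polynomial in $\eta$ with bounded Hessian, which gives the third.
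\end{proof}

The linear equation $h'=h+IB(h',\mathbf f)$ reduces at $\eta=0$ to a Volterra equation with kernel
\[K_k(t,s)=-\hat W(k)|k|^2\,\tau(u)\,D_u(k,0)\,\hat f_{\nu s}(k\tau(u)),\qquad u=t-s\ge0.\]
Let $1+R_k=(1-K_k)^{-1}$. Likewise let $R^\theta_k(u)$ be the resolvent of the frozen convolution kernel $K^\theta_k(u)=-\hat W(k)|k|^2u\hat f_\theta(ku)$.

\begin{lem}\label{lem:res}
For each $n$ and for $N$ large, uniformly in $k\ne0$ and $0\le s\le t\le t'$,
\[|R_k(t,s)|+|R^\theta_k(t-s)|\lesssim_n\jp{t-s}^{-n},\qquad|R_k(t,s)-R_k^{\nu t'}(t-s)|\lesssim_n\nu\jp{t'-t}\jp{t-s}^{-n}.\]
\end{lem}

\begin{proof}
The kernels $K^\theta_k$ decay rapidly, uniformly in $k,\theta$. The Fourier--Laplace transform of $R^\theta_k$ is $\Dc_{f_\theta}^{-1}-1$. By~\eqref{eq:Pen} and the Paley--Wiener theorem, $\jp u^nR^\theta_k$ is bounded in $L^2(\R_+)$ for every $n$. The identity $R^\theta_k=K^\theta_k+K^\theta_k*R^\theta_k$ makes this a pointwise bound. By the resolvent identity, $R^\theta_k$ is Lipschitz in $\theta$ in the same weighted norms.

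Next, $|K_k(t,s)-K_k^{\nu s}(t-s)|\lesssim_n\nu\jp{t-s}^{-n}$, by Taylor's formula for $t-s\le\nu^{-1}$ and by Lemma~\ref{lem:damp} otherwise. With $R'(t,s):=R^{\nu s}_k(t-s)$ we get $(1-K_k)(1+R')=1-E$, where $|E(t,s)|\lesssim_n\nu\jp{t-s}^{-n}$. For $n\ge2$, causal kernels with this decay form a Banach algebra, and a Neumann series for $(1-E)^{-1}$ concludes the proof.
\end{proof}

The solution of the linear equation is thus
\begin{equation}\label{eq:G}
\Gc h:=h+IB\big((1+R)h,\mathbf f\big),\qquad\text{and}\qquad \Gc h=(1+R)h\quad\text{at $\eta=0$}.
\end{equation}
With $\Nc(h,h'):=\e\Gc IB(h,h')$, equation~\eqref{eq:g0} becomes
\begin{equation}\label{eq:g}
g=g^{(0)}+\Nc(g,g),\qquad g^{(0)}:=\Gc\gamma.
\end{equation}

Fix $\lambda>0$ such that $\sum_l|\hat W(l)|e^{3\lambda|l|}<\infty$. For a large constant $Q$, chosen in Section~\ref{sec:boot}, put
\[w(k,\eta):=\min\big(e^{\lambda|k|+|\eta|/\Lambda},N^Q\big),\qquad\|h\|_t:=\sup_{s\le t}\sup_{k,\eta}\frac{|h_s(k,\eta)|}{w(k,\eta)}.\]
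We call $(k,\eta)$ \emph{active} if $|k|\le L$ and $|\eta|\le L\Lambda$. Elsewhere $w=N^Q$.

As the force is bounded, there is an overwhelming event $\Omega_0$ on which all velocities stay below $N^2$ and all trajectories are locally $\frac13$-H\"older with constant $N^3$.

\begin{lem}[Crude bounds]\label{lem:crude}
We have $\|\Nc(h,h')\|_t\le N^{A+2}\|h\|_t\|h'\|_t$. Any function $h$ obtained from $g$ by finitely many sums and applications of $\Nc$ satisfies $|h|\le N^C$. On $\Omega_0$, it also satisfies $|\partial_\eta^\alpha h|\lesssim_\alpha N^{C+2|\alpha|}$, and it is $\frac13$-H\"older in time on active modes with constant $N^C$. Here $C$ does not depend on $Q$ or $\alpha$.
\end{lem}

\begin{proof}
We have $|B(h,h')|\lesssim|\eta|w\|h\|_t\|h'\|_t$. Moreover $D_u^{1/2}w(k,\eta_u)\lesssim w(k,\eta)$. This is clear if $k=0$ or $|k|>L$, and otherwise follows from $|\eta_u|\le|\eta|+Lu$ and Lemma~\ref{lem:damp}. By the Cauchy--Schwarz inequality, $\int_0^tD_u^{1/2}|\eta_u|\,du\lesssim(t/\nu)^{1/2}$. Since $\Nc$ involves $IB$ at most twice, the first claim follows.

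The same argument applies with $w=1$ and, by Lemma~\ref{lem:damp}, to $\eta$-derivatives. The stated bounds hold for $g$ itself. Finally, $\partial_tIh=h+((k-\nu\eta)\cdot\nabla_\eta-\nu\eta\cdot\Theta\eta)Ih$ gives the time regularity.
\end{proof}

\subsection{Multiple stochastic integrals}
For deterministic functions $h(z)\in\mathbb C$ and $h'(s,z)\in\mathbb C^d$, let $\tilde h=h-\int hf_\circ$ and
\[\Mc_0(h):=\e\sum_i\tilde h(Z^i_0),\qquad\Mc_+(h'):=\e\sum_i\int h'(s,Z^i_s)\cdot dB^i_s.\]
We define $\Ic(h_1\otimes\cdots\otimes h_p\otimes h'_1\otimes\cdots\otimes h'_q)$ as the product of two factors. The first is $\e^p\sum\prod_b\tilde h_b(Z_0^{i_b})$, summed over distinct indices $i_1,\ldots,i_p$. The second is the sum of the $q!$ time-ordered iterated It\^o integrals of $\Mc_+(h'_1),\ldots,\Mc_+(h'_q)$.

We extend $\Ic$ linearly to deterministic superpositions $H$ of such products. We assume that they are supported in times at most $N^C$, and that the total mass of the superposition and the $z$-derivatives of the factors are polynomially bounded.

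The Hermite identity for continuous martingales~\cite[Ch.~IV, \S3]{RY} gives, after polarization,
\begin{equation}\label{eq:prod+}
\prod_b\Mc_+(h'_b)=\sum_{\text{partial pairings}}\Ic\Big(\bigotimes_{b\text{ unpaired}}h'_b\Big)\prod_{\text{pairs }\{b,b'\}}\iint h'_b\cdot h'_{b'}\,d\mu_s\,ds.
\end{equation}
Newton's identities for symmetric polynomials give, with universal coefficients $c_\pi$,
\begin{equation}\label{eq:prod0}
\prod_b\Mc_0(h_b)=\sum_{\text{partitions }\pi}c_\pi\,\Ic\Big(\bigotimes_{\{b\}\in\pi}h_b\Big)\prod_{U\in\pi,\ |U|\ge2}\e^{|U|-2}\int\prod_{b\in U}\tilde h_b\,d\mu_0.
\end{equation}

\begin{lem}[Pathwise bound]\label{lem:mart}
For a kernel $H$ with $p$ initial variables and $q$ dynamical variables,
\[|\Ic(H)|^2\prec\int|H|^2\,d(\mu_0+f_\circ)^{\otimes p}\otimes(d\mu_s\,ds)^{\otimes q}.\]
\end{lem}

\begin{proof}
Let $Y$ be a real continuous martingale starting at $0$. Then $\exp(\beta Y-\frac12\beta^2\langle Y\rangle)$ is a supermartingale for all $\beta\in\R$. A union bound over dyadic values of $\pm\beta$ gives $|Y|^2\prec\langle Y\rangle$. For a square-integrable discrete martingale, the same holds with $\langle Y\rangle$ replaced by the sum of the quadratic variation and its predictable version~\cite[Lemma~B.1]{BT}.

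We argue by induction on $p+q$, allowing the initial sums to be restricted to indices below a given one. Split $\Ic(H)$ according to the variable that carries the latest time or, if $q=0$, the largest index. Each piece is the final value of a martingale. Its variation is bounded by a constant times
\[\iint|Y_s(z)|^2\,d\mu_s(z)\,ds\qquad\text{or}\qquad\frac1N\sum_i\Big(|Y_i(Z^i_0)|^2+\int|Y_i|^2f_\circ\Big),\]
respectively. Here $Y_s(z)$ and $Y_i(z)$ are multiple integrals with one variable less. The induction hypothesis applies to them for each fixed $(s,z)$ or $(i,z)$. By smoothness in $z$ it applies simultaneously to all $z$ with $|v|\le N^2$, hence on $\Omega_0$ at the random points $Z^i$. Integrating in $s$, or summing in $i$, proves the claim.
\end{proof}

\section{Tree expansion}\label{sec:tree}

\subsection{Trees and contractions}
For $j\ge1$ we define
\[g^{(j)}:=\sum_{j_1+j_2=j-1}\Nc(g^{(j_1)},g^{(j_2)}).\]
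Lemma~\ref{lem:crude} applies to these functions, because $g^{(0)}=g-\Nc(g,g)$. Unfolding~\eqref{eq:G}, we write $g^{(j)}_t(k,\eta)$ as a finite sum of \emph{trees of order $j$}, which we now describe.

A tree is made of \emph{lines} that run backward in time and carry a wave number and a frequency. The \emph{root line} starts from $(t,k,\eta)$. Along each segment of a line, the wave number is constant, the frequency evolves as $\eta_u$, and the damping $D_u$ is collected.

Segments are separated by \emph{vertices}. A vertex $b$ has a time $t_b$ and a wave number $l_b\ne0$. It contributes $-(l_b\cdot\eta(t_b))\hat W(l_b)$ and subtracts $l_b$ from the wave number of its line. It also starts a \emph{child line} from $(t_b-u_b,l_b,0)$, where the lag $u_b\ge0$ is integrated against $\delta_0+R_{l_b}(t_b,t_b-u_b)\,du_b$. A line ends in one of three ways:
\begin{enumerate}[---]
\item at time $0$, with an \emph{initial leaf} $g_0$;
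\item with a \emph{noise leaf} $dM_s$;
\item at a \emph{terminal vertex} $b$, which brings its wave number to $0$ and has the extra factor $\hat f_{\nu t_b}(\eta(t_b))$.
\end{enumerate}
There are $j$ non-terminal vertices, each with a factor $\e$. Since every vertex starts a line, there are $j+1$ leaves. The value $X$ of the tree is obtained by integrating over times and lags and summing over wave numbers.

On a line that starts from $(t_0,k_0,\eta_0)$, the frequency at time $s$ is
\begin{equation}\label{eq:eta}
\eta(s)=e^{-\nu(t_0-s)}\eta_0+k_0\tau(t_0-s)-\sum_{b\text{ on the line},\ t_b>s}l_b\,\tau(t_b-s).
\end{equation}

We apply~\eqref{eq:prod+}--\eqref{eq:prod0} to the leaves and expand the products of the $\tilde h_b$. In each resulting term, a leaf is of one of the following kinds.
\begin{enumerate}[---]
\item It is \emph{free} if it is an argument of $\Ic$.
\item It is \emph{averaged} if it is an initial leaf integrated alone against $f_\circ$.
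\item Otherwise it belongs to a \emph{bracket}. This is either a pair of noise leaves integrated against $d\mu_s\,ds$, or a group of $p\ge1$ initial leaves integrated against $\mu_0$ with a factor $O(\e^{(p-2)_+})$.
\end{enumerate}
Let $P=(P_s(v))_s$ be a deterministic profile, and write $\mu_s=P_s+(\mu_s-P_s)$ in every bracket. A bracket with $P_s$ is called \emph{closed}, and one with $\mu_s-P_s$ is called \emph{marked}. We denote by $\bar X[P]$ the sum of the terms with no free leaf and no marked bracket, and by $\bar g^{(j)}[P]$ the sum of the $\bar X[P]$ over all trees of order $j$. These are deterministic, and $\bar g^{(0)}=0$. For a fixed integer $n$, profiles are measured by
\[[P]:=\sup_{s,\eta}\max_{|\alpha|\le n}\frac{|\partial^\alpha\hat P_s(\eta)|}{\Gamma(\eta)}.\]

We shall also need \emph{open trees}. They are obtained by freezing the time $s$ of one non-terminal vertex, and then replacing either its child line by $1$, or the continuation of its own line by $e^{-i\eta(s)\cdot v}$ for a fixed $v\in\R^d$. Let $k'$ be the wave number at this open end. Let $\xi'=e^{-\nu(t-s)}\eta$ if the open end is on the root line, and $\xi'=0$ otherwise.

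\subsection{Estimates on trees}
We say that $(\mathrm H_t)$ holds if, for $s=0$ and for all $s<t$, there is a positive measure $\pi_s$ on $\R^d$ such that
\begin{gather}
|\hat\mu_s(0,\eta)|+|\hat\pi_s(\eta)|\la\Gamma(\eta)\qquad\text{for }|\eta|\le C\Lambda,\label{eq:H1}\\
\Big|\int e^{-ik\cdot x}\Phi(v)\,d(\mu_s-P_s)\Big|\la\rho\,w(k,\xi)\,\|\Phi\|_{L^2(\pi_s)}.\label{eq:H2}
\end{gather}
The second bound is required for all $k,\xi$ and all superpositions $\Phi$ of the waves $e^{-i\eta\cdot v}$ with $|\eta-\xi|\le C\Lambda$. Here $C$ is a large constant that depends on the order of the trees. We also require that $\pi_s$ be bounded by $N$ times the velocity marginal of $\mu_s$, plus a deterministic measure with bounded mass and with negligible mass outside $\{|v|\le N^2\}$.

\begin{prop}\label{prop:tree}
Let $X$ be a tree of order $j$ with root $(t,k,\eta)$, where $|k|\le L$ and $|\eta|\le2L\Lambda$. Set $\Gamma_k=1$ if $k\ne0$, and $\Gamma_0=T\Gamma(\eta)$.
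\begin{enumerate}[(i)]
\item $\bar X[P]$ vanishes for $k\ne0$. For $k=0$ it is a finite sum of multilinear expressions in $P$. Evaluated at $P^1,P^2,\ldots$, each of them, and its $\eta$-derivatives up to order $n$, is $\la\vt^jT^{3/2}\Gamma(\eta)\prod_i[P^i]$.
\item If $[P]\lesssim1$, then
\[\one_{(\mathrm H_t)}|X-\bar X[P]|\prec w(k,\eta)\,\Gamma_k\,\vt^jm^{j+1}.\]
The terms of $X-\bar X[P]$ without marked brackets satisfy this bound with $\Gamma_k\vt^j$ in the right-hand side.
\item If $[P]\lesssim1$ and the tree is open, then its values $X_{\mathbf l}$ at fixed wave numbers $\mathbf l=(l_b)$ satisfy, with an absolute constant $C_*$,
\[\one_{(\mathrm H_t)}\sum_{\mathbf l}w(k',\xi')|X_{\mathbf l}|\prec w(k,\eta)\,T^{C_*}(\vt m)^j.\]
\end{enumerate}
\end{prop}

\begin{proof}
The first two steps are deterministic.

\step1 Localization in time.\\
We discard the contributions in which some $|l_b|$ exceeds $L$, some lag exceeds $T$, or some segment with nonzero wave number is longer than $T$. They are negligible, by the analyticity of $W$ and Lemmas~\ref{lem:damp} and~\ref{lem:res}. From now on, the frequency at time $s$ lies within $C\Lambda$ of $e^{-\nu(t-s)}\eta$ on the root line, and within $C\Lambda$ of $0$ on the other lines. In particular all frequencies are $\la T$.

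Fix the wave numbers. Cut the time axis into blocks of length $T$, and prescribe the block of each vertex and of each noise leaf. If a segment has nonzero wave number, then there are only $O(1)$ choices for the block of its lower end, given the blocks above it.

Call a segment \emph{slow} if its wave number is zero and its lower end is a vertex or a noise leaf. Let $u$ be its length, $i$ the difference between the block indices of its ends, and $\eta^+$ the frequency at its upper end. The lower end carries a factor $\la e^{-\nu u}\jp{\eta^+}$. Unless the segment starts at the root, its upper end is a vertex, which carries a factor $\la\jp{\eta^+}$. For $i\ge2$, Lemma~\ref{lem:damp} gives
\[\jp{\eta^+}^2e^{-\nu u}D_u^{1/4}\lesssim(\nu u)^{-1}\lesssim T^2/i.\]
Compared with the bound $T^2$, we gain a factor $(1+i)^{-1}$, whose sum over $i$ is $\la1$. If the slow segment starts at the root, which requires $k=0$, we use instead
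\[\sum_i\sup_{u\ge(i-1)_+T}\jp\eta e^{-\nu u}D_u^{1/4}\lesssim\jp\eta+\frac1{\nu T\jp\eta}\la T\,\Gamma_0.\]
No vertex touches two slow segments, because $l_b\ne0$, and no terminal vertex touches any. These gains can therefore be multiplied.

We bound the weights of the lags by $\delta_0+C\jp u^{-2}du$, and we keep the lags fixed in the estimates below. Apart from the plane waves at the leaves, the integrand of the tree is then
\begin{equation}\label{eq:amp}
\la\ \beta\,(\e T)^j\,T^{-q/2}\prod_{b}|\hat W(l_b)|\prod_{\text{segments}}D^{1/4}\prod_{b\text{ terminal}}\Gamma(\eta(t_b)).
\end{equation}
Here $q$ is the number of noise leaves, for which we used $\nu^{1/2}T\la T^{-1/2}$. The coefficient $\beta$ depends on the prescribed blocks, and its sum over all prescriptions is $\la\Gamma_k$. By the triangle inequality it is enough to treat one prescription.

\step2 Integration along a spanning tree.\\
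Take one or two copies of the tree, with $V$ vertices in total. Suppose that their lines are partitioned into $S$ \emph{classes}, and that each class carries a factor
\[\Gamma\Big(\sum_{\text{lines of the class}}\pm\eta(s)\Big),\]
where $s$ is a fixed time at which these lines end. A line with a terminal vertex $b$ is a class by itself. For such a line we take for $s$ the left end of the block of $t_b$ and extend the line with wave number zero. This changes the last factor in~\eqref{eq:amp} by at most a constant.

Regard each vertex as an edge that joins the class of its own line to the class of its child line. We claim that, if the resulting graph is connected,
\begin{equation}\label{eq:span}
\int\prod_{\text{classes}}\Gamma(\cdots)\prod_{\text{segments}}D^{1/4}\prod_bdt_b\ \la\ T^{V-S+1}.
\end{equation}
Choose a rooted spanning tree of the graph. Let $U$ be a class other than its root, and let $b$ be the edge from $U$ to its parent. Exactly one end of $b$ lies in $U$, on some line $\ell$.

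Suppose first that the block of $t_b$ is within $2/\nu$ of $s$. By~\eqref{eq:eta}, the argument of the factor of $U$ then has the form
\begin{equation}\label{eq:form}
\xi\pm l_b\,y(t_b),\qquad y'\simeq1,
\end{equation}
where $\xi$ depends only on the times of the other edges at $U$.

Otherwise, $\ell$ contains a stretch of whole blocks without vertices, of length $\gtrsim1/\nu$, below $t_b$ and within $2/\nu$ of it. This stretch has wave number zero, so its damping is at most $\exp(-c|\eta(s')|^2)$, where $s'$ is its midpoint. A fixed power of this damping is $\lesssim\Gamma(\eta(s'))$, and $\eta(s')$ again has the form~\eqref{eq:form}.

We keep one factor of this form for each non-root class, bound all other factors by constants, and drop the ordering of times inside blocks. Since $|l_b|\ge1$, we have
\[\sup_\xi\int_{\text{block}}\Gamma(\xi\pm l_by(t_b))\,dt_b\la1.\]
We now integrate over the edges of the spanning tree, starting with those closest to its root. At each stage the variable occurs in only one remaining factor. Each of the other $V-S+1$ variables contributes $T$, which proves~\eqref{eq:span}. If some times are frozen, some class factors are missing, or the graph is disconnected, the same argument applies to a spanning forest. Each such defect costs at most a factor $T$.

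\step3 Proof of (i).\\
The classes are the terminal lines, the closed brackets, and the averaged leaves. Each of the latter two forces the wave numbers of its leaves to sum to zero. The wave numbers of all leaves sum to $k$, so $\bar X=0$ unless $k=0$.

Each class carries a factor of the type used in Step~2. The time integral in a noise bracket gives a factor $T$, which cancels the two factors $T^{-1/2}$ in~\eqref{eq:amp}. In~\eqref{eq:span}, each terminal vertex cancels with its own class. A class with $p$ leaves contributes
\[\e^{(p-2)_+}T^{-1}\le T^{-p/2},\]
since $\e^2T\le1$. There are $j+1$ leaves, so the total is
\[\la\beta\,(\e T)^j\,T^{j+1}\,T^{-(j+1)/2}=\beta\,\vt^jT^{1/2}.\]
Summing over blocks and wave numbers gives the bound without derivatives.

An $\eta$-derivative acts only on the root line, on which $\partial\eta(s)/\partial\eta=e^{-\nu(t-s)}$. It may fall on a linear frequency factor, on a damping factor, or on the factor of the class of that line. In the first two cases the bounds of Step~1 are unchanged, by Lemma~\ref{lem:damp}. The last case is covered by the definition of $[P]$ and the Schwartz bounds on $f_\theta$.

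\step4 Proof of (ii).\\
Consider a term with at least one free leaf or marked bracket. Freeze the variables $(s,z)$ of the marked brackets and carry out all deterministic integrations. What remains is a multiple integral $\Ic(H)$. As a function of each frozen $z$, it has a single wave number, and its frequencies lie in a ball of radius $C\Lambda$.

Apply~\eqref{eq:H2} to the marked brackets one after the other, and the Cauchy--Schwarz inequality to their times. Each $l_b$ affects two lines, and the root line enters at most one bracket. Hence the product of the weights from~\eqref{eq:H2} is
\begin{equation}\label{eq:wprod}
\lesssim w(k,\eta)\prod_be^{2\lambda|l_b|},
\end{equation}
which is summable against $\prod_b|\hat W(l_b)|$. Next apply Lemma~\ref{lem:mart}, simultaneously in the frozen variables. We are left with the integral of $|H|^2$ against $\pi_s$ in the marked variables, and against $\mu_s$ or $\mu_0+f_\circ$ in the free variables.

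Expanding the square produces two copies of the tree. A free leaf forms a class with its copy, and so does a marked bracket. By~\eqref{eq:H1}, these classes carry factors of the type used in Step~2. Here the root frequency cancels between the two copies, so the arguments are indeed at most $C\Lambda$. Closed brackets, averaged leaves and terminal lines form separate classes in each copy. The graph is connected, since at least one class meets both copies.

As before, the integrals over noise times cancel the factors $T^{-1/2}$. An unmarked class with $p$ leaves contributes at most $T^{-p/2}$. A marked bracket with $p$ leaves gives a class with $2p$ leaves, which contributes
\[\rho^2\e^{2(p-2)_+}T^{-1}\le m^{2p}T^{-p}.\]
For $p=1$ this is $\rho\le1\le m$, and for $p\ge2$ it follows from $\rho^2T=m^4$ and $\e^2T\le1$. Apart from~\eqref{eq:wprod}, the square of the term is therefore
\[\prec\beta^2(\e T)^{2j}\,T^{2j+1}\,T^{-(j+1)}m^{2(j+1)}=\beta^2\vt^{2j}m^{2(j+1)}.\]
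Without marked brackets, neither $m$ nor $w$ appears. Taking square roots and summing proves~(ii).

\step5 Proof of (iii).\\
We repeat Steps~3 and~4. In each copy, one time is frozen, at most one line has no class factor, and there is one leaf less. By the end of Step~2, and since $\Gamma_k\lesssim T$, this costs an absolute power of $T$. The weight $w(k',\xi')$ of the open end is included in~\eqref{eq:wprod} in the same way as that of a marked bracket.
\end{proof}

\section{Convergence of the expansion}\label{sec:boot}

We fix integers $J_1\ll J\ll Q\ll Q'$, in this order. They are specified in the proof of Proposition~\ref{prop:boot}. The \emph{grid} consists of the times and frequencies whose coordinates are multiples of $N^{-Q'}$.

\subsection{The reference profile}
If $d\ge3$, we simply set $f^*_s=P_s=f_{\nu s}$ and $n=0$.

If $d=2$, the error $\mu_s-f_{\nu s}$ is too large for~\eqref{eq:H2}, and we have to correct the profile. Choose $n\ge1$ with $\vt^{n/2}\le\rho$. Take a Schwartz function $0\le\psi\le1$ with $\psi(0)=1$ and with $\hat\psi$ compactly supported, and set
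\[\chi(v):=1-\big(1-\psi(\vt^{1/2}v)\big)^n.\]
In Fourier variables, multiplication by $\chi$ is a convolution. Its kernel is bounded in $L^1$ and supported in $\{|\eta|\lesssim\vt^{1/2}\}$, and it reproduces polynomials of degree less than $n$. Hence
\begin{equation}\label{eq:chi}
[\chi P]\lesssim[P],\qquad|\widehat{(1-\chi)P_s}|\lesssim\rho\,[P]\,\Gamma.
\end{equation}
Let $\zeta$ be a smooth cutoff that equals $1$ on $\{|\eta|\le L\Lambda\}$ and vanishes outside the double ball. We look for $f^*_s=f_{\nu s}+\varphi_s$, with $\varphi$ constant from one grid time to the next, such that at all grid times
\begin{equation}\label{eq:fix}
\hat\varphi_t(\eta)=\e\,\zeta(\eta)\sum_{j=1}^J\bar g^{(j)}_t[\chi f^*](0,\eta).
\end{equation}
By Proposition~\ref{prop:tree}(i), the right-hand side is a polynomial in $\varphi$ whose size and Lipschitz constant on $\{[\varphi]\le1\}$ are $\la\e\vt T^{3/2}=\vt^2$. So there is a solution with $[\varphi]\la\vt^2$, and it satisfies $\varphi_0=0$. We set $P=\chi f^*$.

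In all dimensions, our bootstrap assumption at time $s$ is
\begin{equation}\label{eq:boot}
|\hat\mu_s(k,\eta)-\one_{k=0}\hat f^*_s(\eta)|\le\vt^{1/2}\rho\,\Gamma(\eta)\,w(k,\eta)\qquad\text{for all }k,\eta.
\end{equation}

\begin{lem}\label{lem:H}
If~\eqref{eq:boot} holds for $s=0$ and for all $s<t$, then $(\mathrm H_t)$ holds.
\end{lem}

\begin{proof}
The bound on $\hat\mu_s$ in~\eqref{eq:H1} is immediate. If $d\ge3$, we take for $\pi_s$ the velocity marginal of $\mu_s+f_{\nu s}$, and~\eqref{eq:H2} is the Cauchy--Schwarz inequality.

Let $d=2$, and write $\mu_s-P_s=\chi(\mu_s-f^*_s)+(1-\chi)\mu_s$. In dimension two, the $L^2$ norm of $\Gamma$ on any ball of radius $O(\Lambda)$ is $\la1$. Plancherel's identity and~\eqref{eq:boot} therefore give
\[\Big|\int e^{-ik\cdot x}\Phi\chi\,d(\mu_s-f^*_s)\Big|\la\rho\,w(k,\xi)\Big(\int|\Phi|^2\,\vt\chi\,dv\Big)^{1/2}.\]
The Fourier transform of $\vt\chi$ is bounded and supported in the unit ball.

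Let $\sigma_s$ be the velocity marginal of the positive measure $(1-\chi)\mu_s$. By~\eqref{eq:chi} and~\eqref{eq:boot}, we have $|\hat\sigma_s|\lesssim\rho\Gamma$ on $\{|\eta|\le C\Lambda\}$. In particular its mass is $O(\rho)$, whence
\[\int|\Phi|\,d\sigma_s\lesssim\rho\Big(\int|\Phi|^2\rho^{-1}d\sigma_s\Big)^{1/2}.\]
Thus $\pi_s=\vt\chi\,dv+\rho^{-1}\sigma_s$ has all the required properties.
\end{proof}

\subsection{Remainder estimate and bootstrap}
Let $g^{\le J}=\sum_{j=0}^Jg^{(j)}$ and $r=g-g^{\le J}$.

\begin{prop}\label{prop:boot}
With overwhelming probability,~\eqref{eq:boot} holds for all $s\le N^A+\frac12$, and $\|r\|_{N^A+1/2}\le N^{-2}$.
\end{prop}

\begin{proof}
We work on an overwhelming subset of $\Omega_0$ on which the bounds obtained from Proposition~\ref{prop:tree} hold at all grid points with active $(k,\eta)$. By Lemma~\ref{lem:crude}, passing from these points to the norm $\|\cdot\|_t$ produces an error $N^{-D}$, where $D$ is as large as we wish once $Q,Q'$ are large in terms of $J$.

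\step1 If $(\mathrm H_t)$ holds at a grid time $t$, then $\|r\|_t\le N^{-2}$.\\
By~\eqref{eq:g},
\[r=\Lc r+\Nc(r,r)+E,\qquad\Lc r:=\Nc(g^{\le J},r)+\Nc(r,g^{\le J}),\]
where $E$ is a sum of trees of orders between $J+1$ and $2J+1$. Proposition~\ref{prop:tree} yields
\[\|g^{\le J}\|_t\le N,\qquad\|E\|_t\le N(\vt m)^J+N^{-D}.\]
By Lemma~\ref{lem:crude}, the norm of $\Lc$ is then at most $N^{A+4}$.

We need a better bound on $\Lc^{J_1}r$. This is a sum of trees of order at least $J_1$, each of which has one factor $r_s(k',\eta')$ at a vertex. Up to negligible terms, $|\eta'-\xi'|\le C\Lambda$.

Convolve $r_s(k',\cdot)$ with the Fourier transform of a smooth velocity cutoff that equals $1$ on $\{|v|\le N^3/2\}$ and vanishes for $|v|\ge N^3$. This changes $r$ by a negligible amount, by Taylor's formula and the derivative bounds of Lemma~\ref{lem:crude}. In the convolution, frequencies at distance more than $2C\Lambda$ from $\xi'$ contribute negligibly. Hence, up to negligible errors,
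\[r_s(k',\eta')=\int_{|v|\le N^3}e^{-i\eta'\cdot v}\varsigma_{s,k'}(v)\,dv,\qquad|\varsigma_{s,k'}|\lesssim\Lambda^d\,w(k',\xi')\,\|r\|_t.\]
So $\Lc^{J_1}r$ is a superposition of open trees. We bound $\varsigma$ by its supremum and integrate Proposition~\ref{prop:tree}(iii) over $s$ and $v$. At each grid point this gives
\[|\Lc^{J_1}r|\le\Xi\,w\,\|r\|_t+N^{-D},\qquad\one_{(\mathrm H_t)}\Xi\prec N^{A+3d}\Lambda^dT^{C_*}(\vt m)^{J_1}.\]
We choose $J_1$, depending only on $a,d,A$, so that the last bound is at most $N^{-1}$. Iterating the equation for $r$, we find
\[\|r\|_t\le N^{C_1}\big(\|r\|_t^2+(\vt m)^J+N^{-D}\big),\]
with $C_1$ independent of $J$. We then choose $J$, and afterwards $Q,Q'$, so that $(\vt m)^J+N^{-D}\le N^{-2C_1-3}$. The same inequality holds at all earlier grid times. Moreover $r_0=0$, and $\|r\|_t$ varies by at most $N^{-D}$ between consecutive grid times. It follows that $\|r\|_t\le N^{-C_1-2}$.

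\step2 Closing the bootstrap.\\
For non-active modes,~\eqref{eq:boot} is trivial. At time $0$, Lemma~\ref{lem:mart} gives $g_0\prec1$. Since $\e\le\e T\Gamma\le\vt\rho\Gamma$, this proves~\eqref{eq:boot} for $s=0$.

Let $t$ be a grid time such that~\eqref{eq:boot} holds for all $s<t$. By Lemma~\ref{lem:H} and Step~1,
\[\hat\mu_t-\mathbf f_t=\e\sum_{j=1}^J\bar g^{(j)}_t[P]+\e\sum_{j=0}^J\big(g^{(j)}_t-\bar g^{(j)}_t[P]\big)+O(\e N^{-2}w).\]
By Proposition~\ref{prop:tree}(ii), the second term is $\prec\e Tm\,\Gamma w\le\vt\rho\,\Gamma w$. If $d=2$, the first term equals $\one_{k=0}\hat\varphi_t$ on active modes, by~\eqref{eq:fix}. If $d\ge3$, it is $\la\vt^2\Gamma$. In both cases~\eqref{eq:boot} holds at time $t$ with a spare factor $\vt^{1/4}$. By the continuity of $\mu$, and because $\varphi$ is piecewise constant, it then holds until the next grid time. Induction over the grid concludes the proof.
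\end{proof}

\section{The Lenard--Balescu correction}\label{sec:LB}

\subsection{The first tree}
We first compute the contraction of $g^{(1)}$ with the mean-field profile $(f_{\nu s})_s$. This is the classical calculation behind~\eqref{eq:LB}, compare~\cite{Lenard,Balescu,DSR}, together with an error estimate for the friction.

\begin{lem}\label{lem:LB}
Uniformly in $t\ge0$,
\[\e\,\bar g^{(1)}_t[f_{\nu\cdot}](0,\eta)=\frac1{N\nu}\hat f^{(1)}_{\nu t}(\eta)+O\big(N^{-1}\jp\eta^C\big).\]
\end{lem}

\begin{proof}
Let $\gamma^\circ$ be the fluctuation field of non-interacting particles with the same bath and the same initial law, and let $g^\circ=\Gc\gamma^\circ$. For these particles the mean empirical measure is $f_{\nu s}$. Since $\Gc$ is the identity on the mode $k=0$, the product formulas give
\begin{equation}\label{eq:first}
\e\,\bar g^{(1)}_t[f_{\nu\cdot}](0,\cdot)=\frac1N\int_0^tS_{t-s}\,\E B(g^\circ_s,g^\circ_s)(0,\cdot)\,ds.
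\end{equation}

\step1 Freezing the coefficients.\\
For $k\ne0$ and $u\ge0$ we have
\[\E\big[\gamma^\circ_{s+u}(k,\eta)\gamma^\circ_s(-k,\eta')\big]=D_u(k,\eta)\hat f_{\nu s}(\eta_u+\eta').\]
By~\eqref{eq:G}, the quantity $\E[g^\circ_s(-k,0)g^\circ_s(k,\eta)]$ is a sum of integrals of this bounded covariance over at most three lags. Each lag is weighted either by $R_{\pm k}$ or by $\hat W(k)(k\cdot\eta_u)D_u\hat f(\eta_u)$. By Lemmas~\ref{lem:damp} and~\ref{lem:res}, these weights decay faster than any power of the lag, up to powers of $\jp\eta\jp k$.

We replace every profile by $f:=f_{\nu s}$, every resolvent by the frozen one, $D_u$ by $1$, and $\eta_u$ by $\eta+ku$. Each replacement costs $\nu$ times a polynomial in the lags. We then extend the lag integrals to infinity. The total error is $O(\jp\eta^C\jp k^C(\nu+\jp s^{-2}))$.

\step2 The frozen problem.\\
The frozen covariance is that of the field $\gamma_t(k,\eta)=\int e^{-i(\eta+kt)\cdot v}\xi_k(dv)$, where the $\xi_k=\overline{\xi_{-k}}$ are white noises with intensity $f$. The corresponding density mode is
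\[\varrho_k(t)=\int\frac{e^{-ik\cdot vt}}{\Dc_f(k,k\cdot v)}\,\xi_k(dv).\]
In velocity variables, the linear field is
\[g_k(t,v)=e^{-ik\cdot vt}\xi_k+i\hat W(k)\,k\cdot\nabla f(v)\int_0^\infty e^{-ik\cdot vu}\varrho_k(t-u)\,du,\]
and the quadratic term is $-\Div_v\sum_kik\hat W(k)\,\E[\varrho_{-k}g_k]$. We compute, in the sense of distributions,
\[\E[\varrho_{-k}g_k]=\frac{f(v)}{\overline{\Dc_f(k,k\cdot v)}}+i\hat W(k)\,k\cdot\nabla f(v)\int\frac{f(v_*)}{|\Dc_f(k,k\cdot v_*)|^2}\int_0^\infty e^{-ik\cdot(v-v_*)u}\,du\,dv_*.\]
After adding the terms $\pm k$, only the imaginary part of this expression contributes. We have
\[\operatorname{Re}\int_0^\infty e^{-iyu}du=\pi\delta(y),\qquad\operatorname{Im}\Dc_f(k,\omega)=-\pi\hat W(k)\int k\cdot\nabla f(v_*)\,\delta(\omega-k\cdot v_*)\,dv_*.\]
Hence the quadratic term equals $\LB(f)$.

\step3 Conclusion.\\
We have shown that
\[\E B(g^\circ_s,g^\circ_s)(0,\eta)=\widehat{\LB(f_{\nu s})}(\eta)+O\big(|\eta|\jp\eta^C(\nu+\jp s^{-2})\big).\]
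Under $S_{t-s}$ the factor $|\eta|$ becomes $e^{-\nu(t-s)}|\eta|$, so the time integral of the error is bounded by a power of $\jp\eta$. The claim follows from~\eqref{eq:first} and Duhamel's formula for~\eqref{eq:f1}.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{prop:boot} and Lemma~\ref{lem:H}, the condition $(\mathrm H_t)$ holds for all $t\le N^A$ with overwhelming probability. Let $k=0$ and $|\eta|\le\Lambda$, so that $w\lesssim1$. We examine the terms of $\hat\mu=\mathbf f+\e\sum_jg^{(j)}+\e r$.

The term $g^{(0)}_t(0,\eta)=\gamma_t(0,\eta)$ is centered. Its initial part has a bounded kernel, and its noise part has bracket at most $\int_0^\infty2\nu\,\eta_u\cdot\Theta\eta_u\,D_u^2\,du\le1$. Hence it is $\prec1$.

For $j\ge2$, Proposition~\ref{prop:tree} and $m^2\le T^{1/2}$ give
\[\e g^{(j)}\prec\e T^{3/2}\vt^j+\e T\vt^jm^{j+1}\lesssim\vt^2(\vt m)^{j-1}.\]

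A tree of order $1$ has two leaves. If both are free, it contributes $\prec\e T\vt=\vt^2T^{-1/2}$. Otherwise it has no free leaf and at most one bracket, which only involves $\hat\mu_s(0,\eta')$ with $|\eta'|\le C\Lambda$. For these frequencies $|\hat\mu_s-\hat f_{\nu s}|\la\vt^{1/2}\Gamma$, by~\eqref{eq:boot} and the bound on $\varphi$. The estimate in Step~3 of the proof of Proposition~\ref{prop:tree} only uses such a pointwise bound, so it applies pathwise. Replacing $\mu_s$ by $f_{\nu s}$ in the bracket therefore costs $\la\vt^{5/2}$.

Recall that $\vt^2\la(N\nu)^{-1}$ and that $\e r=O(N^{-2})$. With Lemma~\ref{lem:LB} we obtain
\begin{equation}\label{eq:final}
\hat\mu_t(0,\eta)-\hat f_{\nu t}(\eta)-\frac1{N\nu}\hat f^{(1)}_{\nu t}(\eta)-\e\gamma_t(0,\eta)\prec\frac{\jp\eta^C}{N\nu}\big(\vt m+\vt^{1/2}+T^{-1/2}+\nu\big).
\end{equation}
The last factor is at most $N^{-2c}$ for some $c=c(a,d)>0$. By continuity,~\eqref{eq:final} holds simultaneously for all $t\le N^A$ and $|\eta|\le\Lambda$. We integrate it against the Fourier transform of $\phi$, for which the frequencies $|\eta|>\Lambda$ are negligible. This proves~(ii). Taking expectations removes $\gamma$ and proves~(i), since all terms are polynomially bounded on the exceptional event.

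Finally, let $d=2$, so that $m=1$. For $k\ne0$, Propositions~\ref{prop:tree} and~\ref{prop:boot} give $g_t(k,0)\prec w(k,0)\le e^{\lambda|k|}$. Summing against $\e|k||\hat W(k)|$ proves~(iii).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
By translation invariance, $F^{1,N}$ does not depend on $x$. The first BBGKY equation thus reads
\[\frac d{dt}\int\phi F^{1,N}_t=\nu\int(\Ac^*\phi)F^{1,N}_t-\frac{N-1}N\int\nabla W(x-x_*)\cdot\nabla\phi(v)\,G^{2,N}_t.\]
Integrate this over $[t,t+\nu^{-1}]$. Apply Theorem~\ref{th:main}(i), with $A+1$ in place of $A$, to $\phi$ and to $\Ac^*\phi$. The claim then follows from~\eqref{eq:MF} and~\eqref{eq:f1}.
\end{proof}

\end{document}
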